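\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\bR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ext}{\mathrm{ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
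\numberwithin{equation}{section}

\begin{document}

\title[ ]{Nonlinear stability of toroidal anti-de Sitter black holes\\ with reflecting boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the toroidal anti-de Sitter black holes in $3+1$ dimensions are asymptotically stable as solutions of the vacuum Einstein equations, when the conformal class at infinity is held fixed. No symmetry or analyticity is assumed. The result holds for every flat torus, every mass and every subextremal rotation. A small smooth perturbation exists for all future time and converges, faster than any power of time, to the member of the family with the same energy and momentum.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the initial boundary value problem (IBVP) for the vacuum Einstein equations with negative cosmological constant,
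\begin{equation}\label{Ein}
\Ric_g=-3g,
\end{equation}
in $3+1$ dimensions. The boundary condition is the reflecting one: the conformal class of the timelike boundary at infinity is prescribed.

To describe the solutions of interest, let $\Gamma_0\subset\bR^2$ be a lattice, let $v\in\bR^2$ with $|v|<1$, and set $\Gamma=\{(v\cdot l,l):l\in\Gamma_0\}\subset\bR^{1,2}$. The boundary is the cylinder
$$\cC=\bR^{1,2}/\Gamma\simeq\bR\times T^2,\qquad g_\cC=-dt^2+|dx|^2 .$$
On $\cC\times\{z>0\}$ one has the solution
\begin{equation}\label{BH}
g_\Gamma=z^{-2}\big(-f\,dt^2-2\,dt\,dz+|dx|^2\big),\qquad f=1-z^3,
\end{equation}
of \eqref{Ein}, with conformal infinity at $z=0$ and future event horizon at $z=1$. For $v=0$ this is the toroidal Schwarzschild-AdS metric, or periodic black brane. For $v\ne0$ it is the rotating black hole of Lemos \cite{Le}. The mass has been normalized by rescaling $\Gamma$, so \eqref{BH} is the full subextremal family. The function
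$$t^*=t-v\cdot x+z$$
is $\Gamma$-invariant and has spacelike level sets. For an interval $I$ we set
$$M_I=\{t^*\in I,\ 0\le z\le2\}.$$

The question is whether this family is stable under the evolution \eqref{Ein}. In the AdS/CFT correspondence, \eqref{BH} represents thermal equilibrium in a periodic box, and stability is the statement that nearby states return to equilibrium \cite{HH}. This is a basic premise of the fluid-gravity correspondence \cite{BHMR}, and it is supported by numerical work \cite{CY}.

Nonlinear stability theorems without symmetry are known for black holes with positive or zero cosmological constant, cf.~\cite{HV}, \cite{DHRT}, \cite{KS}. A reflecting boundary changes the problem, since energy can then leave only through the horizon. For spherical horizons, linear fields decay only logarithmically \cite{HS2}, \cite{GH}. Holzegel-Smulevici have conjectured instability in that case, although stability holds in spherical symmetry \cite{HS1}.

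For toroidal horizons, the quasinormal modes have been studied extensively, cf.~\cite{CL}, \cite{KI}. They approach the real axis at high frequency \cite{FL}, so no spectral gap is available. The cause is the family of null geodesics that run along $\cC$ and never fall into the black hole. Dunn-Warnick \cite{DW1} proved polynomial decay for the Klein-Gordon equation on the static metrics \eqref{BH}, and showed that a loss of derivatives is unavoidable. In \cite{DW2} they proved nonlinear stability for the Einstein-Klein-Gordon system under perturbations with toroidal symmetry. That problem is $1+1$ dimensional and does not see these geodesics. To our knowledge, the nonlinear problem without symmetry has remained open.

\medskip

We pose the data on an initial layer, as in \cite{KS}. Let $\cU=\{-3\le t^*\le2,\ 0\le z\le3\}$. A solution $g$ of \eqref{Ein} on $\cU\cap\{z>0\}$ is \emph{admissible} if $z^2g$ extends to a smooth Lorentz metric on $\cU$ which induces the conformal class $[g_\cC]$ at $z=0$. This is the class of solutions that the local theory of Friedrich \cite{F} produces from smooth compatible Cauchy data.

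\begin{theorem}\label{ThmI}
There is an integer $S_0$, and for each $\Gamma$ there are constants $\e_0>0$ and $C$, with the following property. Let $g$ be admissible, with
$$\e:=\|z^2(g-g_\Gamma)\|_{C^{S_0}(\cU)}\le\e_0 .$$
Then there is a linear conformal map $A$ of $\bR^{1,2}$ with $|A-\mathrm{Id}|\le C\e$, and a solution of \eqref{Ein} of the form
\begin{equation}\label{gauge}
z^{-2}\big(-2\,dt\,dz+g_\cC+z^3h\big),\qquad h=h_{ab}(t,x,z)\,dx^adx^b,\quad (x^a)=(t,x^1,x^2),
\end{equation}
with $h$ smooth on the region $M_{[0,\infty)}$ formed with the lattice $A\Gamma$, such that:

{\rm(i)} The restriction of \eqref{gauge} to $M_{[0,1]}$ is the pullback of $g$ by an embedding into $\cU$ which equals $A^{-1}$ at $z=0$.

{\rm(ii)} On $M_{[0,\infty)}$ one has $|h-dt^2|+|\p h|\le C\e(1+t^*)^{-2}$.

{\rm(iii)} For all $j,N\ge0$ one has $|\p^j(h-dt^2)|\le C_{j,N}(1+t^*)^{-N}$, where $C_{j,N}$ depends on $g$.
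\end{theorem}

Since $h=dt^2$ gives \eqref{BH}, the future development of $g$ converges to the black hole $g_{A\Gamma}$. The map $A$ is determined explicitly by the conserved energy and momentum of $g$, cf.~\S2.3.

\begin{corollary}\label{CorII}
The solution in Theorem \ref{ThmI} has a future complete conformal infinity and a non-empty black hole region, whose event horizon converges to $\{z=1\}$. Its boundary stress tensor converges to the equilibrium value $g_\cC+3\,dt^2$, with all derivatives, faster than any power of $t^*$.
\end{corollary}

One step of the proof has a parallel in the work of An-Anderson \cite{AA} on the local IBVP with prescribed conformal class and mean curvature at a finite boundary. They read the constraint equations along the timelike boundary as evolution equations for the boundary quantities which the data leave free. This gives a wave equation on $\cC$ for a scalar, which closes the linearized system at the cost of a loss of derivatives. A similar structure appears at conformal infinity, where the scalar is the energy density. The resulting wave equation on $\cC$, cf.~Remark \ref{sound}, contributes a positive boundary energy, which excludes growing modes. This leads to an integrated decay estimate for the linearized equations, with a fixed loss of derivatives.

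At a finite boundary the loss cannot in general be recovered \cite{LRSW}. At conformal infinity we recover it from the Bel-Robinson energy, whose flux through $\cC$ vanishes. The main point is that, in a suitable null frame, the connection terms in this energy identity are effectively of lower order. It follows that high Sobolev norms grow at most polynomially in time, with an exponent \emph{independent of the number of derivatives}. The linear estimate gives decay at any polynomial rate in exchange for enough derivatives, and the two facts together close the argument.

Several other ingredients come from earlier work. The frame is that of Newman-Unti \cite{NU}. Bel-Robinson estimates are used as in \cite{CK}, and in anti-de Sitter space as in \cite{HLSW}. The red-shift estimate is a version of that of Dafermos-Rodnianski \cite{DR}. The reduction to a Regge-Wheeler equation with a frequency dependent boundary condition is related to the transformation theory of Chandrasekhar \cite{Ch}. For spherical horizons, boundary conditions of this type appear in \cite{MP}, \cite{Ba}, \cite{GH}.

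We do not treat spherical or non-compact horizons, or higher dimensions. No attempt is made to optimize $S_0$.

\medskip

In \S2 we fix the gauge, write down the equations and identify the final state. In \S3 we derive the linearized bulk and boundary equations, and \S4 proves the linear decay estimate. The nonlinear energy estimates are in \S5. The proofs of the results above are completed in \S6.

\section{Background Material.}

Constants below may depend on $\Gamma$, locally uniformly, and on the number of derivatives considered. They never depend on the length of a time interval.

\subsection{The null gauge.}
A metric of the form \eqref{gauge}, with $h$ smooth up to $z=0$, is said to be in \emph{null gauge}. The curves $(t,x)=\mathrm{const}$ are then ingoing null geodesics, called the generators, and $r=1/z$ is an affine parameter. Partial derivatives always refer to the coordinates $(t,x,z)$. We write $\bar g=z^2g$.

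\begin{lemma}\label{nullgauge}
Given $S$, there is $S_0$ such that the following holds. Let $g$ be as in Theorem \ref{ThmI} with $\e$ small, and let $A$ be linear conformal with $|A-\mathrm{Id}|\le C\e$. Then the region $\{t^*-z\ge-2,\ t^*\le1,\ 0\le z\le2\}$, formed with $A\Gamma$, has an embedding into $\cU$ which equals $A^{-1}$ at $z=0$ and puts $g$ in null gauge with $\|h-dt^2\|_{C^S}\le C'\e$.
\end{lemma}

\begin{proof}
Use $A$ to define new coordinates $(t,x)$ on the boundary, and let $g_\cC$ be the corresponding flat metric. By \cite{FG}, the associated geodesic defining function $\varrho$ gives $g=\varrho^{-2}(d\varrho^2+g_\cC+O(\varrho^3))$.

Extend $(t,x)$ as constants along the future ingoing null geodesics which leave the boundary orthogonally to the slices $t=\mathrm{const}$. Then $\nabla t$ is null and geodesic. Define $r$ along each geodesic by $\p_r=\nabla t$. Since $d\varrho/dr=-\varrho^2(1+O(\varrho^3))$, the constant of integration can be fixed so that $z=1/r=\varrho+O(\varrho^4)$, and $z$ is smooth. The new coordinates differ by $O(\varrho^4)$ from those obtained when the $O(\varrho^3)$ term is absent. Together with $g(\p_r,\cdot)=dt$, this gives \eqref{gauge}.

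For $g=g_\Gamma$ and $A=\mathrm{Id}$ the construction returns the original coordinates. The estimate follows from the smooth dependence of solutions of ODEs on parameters, with a finite loss of derivatives.
\end{proof}

We use the following local existence theorem of Friedrich \cite{F}. Consider smooth Cauchy data for \eqref{Ein} whose conformally rescaled fields extend smoothly to the boundary, and a smooth Lorentzian conformal class on the timelike boundary. Suppose the corner conditions hold to all orders. Then there is a local development with a smooth conformal compactification inducing the given class, and it is locally unique up to diffeomorphism.

Suppose a solution in null gauge is smooth on $M_{[0,T]}$, and that $\{t^*=T\}$ and $\{z=2\}$ are spacelike. The data on $\{t^*=T\}$ come from a smooth solution, so they satisfy the hypotheses above. Apply \cite{F} near $z=0$ and \cite{CB} elsewhere, patch by finite speed of propagation, and continue the generators. No condition is needed at $z=2$, which is a future spacelike boundary. Thus:
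\begin{equation}\label{cont}
\text{the solution extends in null gauge to $M_{[0,T']}$, for some $T'>T$.}
\end{equation}

\subsection{The structure equations.}
We use the formalism of Newman-Penrose \cite{NP} for the metric $-g$, with a null tetrad
$$\mathbf l=\p_r,\qquad \mathbf n=-\p_t+U\p_r+X,\qquad \mathbf m=\omega\p_r+\xi$$
which is parallel along $\mathbf l$. Here $X$ and $\xi$ are combinations of $\p_1,\p_2$. The spin coefficients $\kappa,\epsilon,\pi$ vanish, $\rho$ is real, and $\tau=\bar\alpha+\beta$. The radial equations of \cite{NP}, \cite{NU}, with the cosmological term, are
\begin{gather*}
\p_r\rho=\rho^2+|\sigma|^2,\qquad \p_r\sigma=2\rho\sigma+\Psi_0,\qquad \p_r\tau=\rho\tau+\sigma\bar\tau+\Psi_1,\\
\p_r\alpha=\rho\alpha+\bar\sigma\beta,\qquad \p_r\beta=\rho\beta+\sigma\alpha+\Psi_1,\qquad \p_r\gamma=\tau\alpha+\bar\tau\beta+\Psi_2+\tfrac12,\\
\p_r\lambda=\rho\lambda+\bar\sigma\mu,\qquad \p_r\mu=\rho\mu+\sigma\lambda+\Psi_2-1,\qquad \p_r\nu=\bar\tau\mu+\tau\lambda+\Psi_3,\\
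\p_rU=\bar\tau\omega+\tau\bar\omega-\gamma-\bar\gamma,\quad \p_r\omega=\rho\omega+\sigma\bar\omega-\tau,\quad \p_rX=\bar\tau\xi+\tau\bar\xi,\quad \p_r\xi=\rho\xi+\sigma\bar\xi .
\end{gather*}
The Bianchi equations are, for $0\le j\le3$,
\begin{align*}
\mathbf l\Psi_{j+1}-\bar{\mathbf m}\Psi_j&=-j\lambda\Psi_{j-1}-2(2-j)\alpha\Psi_j+(4-j)\rho\Psi_{j+1},\\
\mathbf n\Psi_j-\mathbf m\Psi_{j+1}&=j\nu\Psi_{j-1}+[2(2-j)\gamma-(j+1)\mu]\Psi_j+[2(j-1)\beta-(4-j)\tau]\Psi_{j+1}+(3-j)\sigma\Psi_{j+2}.
\end{align*}

Let $\eth=(\p_1+i\p_2)/\sqrt2$, so that $2\eth\bar\eth=\Delta$. We set $\Psi_j=(-1)^jz^{5-j}\psi_j$ and make the following substitutions, keeping the same letters for the new unknowns:
\begin{equation}\label{subst}
\begin{gathered}
\rho\to-z+z^4\rho,\quad \sigma\to z^4\sigma,\quad(\tau,\alpha,\beta)\to z^3(\tau,\alpha,\beta),\quad \gamma\to\tfrac1{2z}+z^2\gamma,\quad \mu\to-\tfrac1{2z}+z^2\mu,\\
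\lambda\to z^2\lambda,\quad \nu\to z\nu,\quad U\to-\tfrac1{2z^2}+zU,\quad \omega\to z^2\omega,\quad X\to z^3X,\quad \xi\to z\eth+z^4\xi .
\end{gathered}
\end{equation}
Let $y$ denote the collection of new unknowns in \eqref{subst}. The vector fields $\p_z$ and
$$L=-\mathbf n=\p_t-(\tfrac12-z^3U)\p_z-z^3X,\qquad Z=z^{-1}\mathbf m=\eth+z^3\xi-z^3\omega\p_z$$
form a null frame for $\bar g$, with $\p_z$ and $L$ future directed.

\begin{lemma}\label{frame}
For a solution in null gauge, the tetrad can be chosen so that $\psi$ and $y$ are smooth up to $z=0$.
\end{lemma}

\begin{proof}
Consider a smooth null frame $(\p_z,L,Z)$ for $\bar g$ which equals $(\p_z,\p_t-\frac12\p_z,\eth)$ up to $O(z^3)$. Its connection coefficients are $O(z^2)$, and the components of $z^{-1}dz$ agree with their values for $h=0$ up to $O(z^2)$. In the tetrad $(-z^2\p_z,-L,zZ)$, a spin coefficient of boost weight $b$ therefore agrees with its value for $h=0$ up to $O(z^{3+b})$. These are the orders in \eqref{subst}.

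One such frame is given by the Gram-Schmidt process. It has $\epsilon=O(z^4)$, purely imaginary, and $\pi=O(z^3)$. Integrating from $z=0$, we remove $\epsilon$ by a rotation of $\mathbf m$ through an angle $O(z^3)$. We then remove $\pi$ by a null rotation $\mathbf m\to\mathbf m+c\,\mathbf l$ with $c=O(z^2)$. Both steps change $(L,Z)$ by $O(z^3)$.

Finally, the curvature of $\bar g$ is $O(z)$. The $\psi_j$ are the Newman-Penrose components, in the frame $(\p_z,L,Z)$, of the smooth tensor $\cW=z^{-1}\mathrm{Weyl}(\bar g)$.
\end{proof}

In the new unknowns the Bianchi equations are regular at $z=0$:
\begin{equation}\label{B}
\begin{split}
\p_z\psi_{j+1}-\bar Z\psi_j&=z^2\big\{j\lambda\psi_{j-1}-[(5-j)\bar\omega+2(2-j)\alpha]\psi_j-(4-j)\rho\psi_{j+1}\big\},\\
L\psi_j-Z\psi_{j+1}&=z^2\big\{j\nu\psi_{j-1}-[(5-j)U+2(2-j)\gamma-(j+1)\mu]\psi_j\\
&\qquad+[2(j-1)\beta-(4-j)(\tau+\omega)]\psi_{j+1}-(3-j)\sigma\psi_{j+2}\big\}.
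\end{split}
\end{equation}
Let $D_c=z\p_z+c$, and let $\approx$ denote equality up to $z^3$ times a quadratic form in $(y,\bar y)$ with constant coefficients. The radial equations become
\begin{equation}\label{R}
\begin{gathered}
D_2\rho\approx0,\quad D_2\alpha\approx0,\quad D_2\sigma\approx-\psi_0,\quad D_2\tau\approx\psi_1,\quad D_2\beta\approx\psi_1,\quad D_2\gamma\approx-\psi_2,\\
D_1\lambda\approx\tfrac12\bar\sigma,\qquad D_1\mu\approx\tfrac12\rho-\psi_2,\qquad D_1\nu\approx\tfrac12\bar\tau+\psi_3,\\
D_1U\approx\gamma+\bar\gamma,\quad D_1\omega\approx\tau,\quad D_3X\approx-\bar\tau\eth-\tau\bar\eth,\quad D_3\xi\approx-\rho\eth-\sigma\bar\eth .
\end{gathered}
\end{equation}
In the last two equations $\eth$ is a constant vector field. Note that $\psi_4$ does not occur in \eqref{R}.

For $g_\Gamma$ one has $\psi_2=-\frac12$, $U=\mu=\frac12$, $\gamma=\frac14$, and all other unknowns vanish. We let $u$ denote the difference of $(\psi,y)$ and these constants. The frame determines $\bar g$, so $h$ is a smooth function of $(z,u)$ for small $u$, equal to $dt^2$ at $u=0$. Conversely, by the proof of Lemma \ref{frame}, the $C^S$ norm of $u$ is bounded by a multiple of the $C^{S+2}$ norm of $h-dt^2$ when the latter is small.

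\subsection{Geometry at the boundary.}

\begin{lemma}\label{bdry}
At $z=0$ one has
\begin{equation}\label{BC}
\psi_0=4\bar\psi_4,\qquad \psi_1=2\bar\psi_3,\qquad \psi_2=\bar\psi_2,
\end{equation}
\begin{equation}\label{constr}
\p_t\psi_1=\eth\psi_2+\tfrac12\bar\eth\psi_0,\qquad \p_t\psi_2=\Re\bar\eth\psi_1 .
\end{equation}
\end{lemma}

\begin{proof}
At $z=0$, the tensor $z^{-1}\mathrm{Riem}(\bar g)$ is a constant multiple of the Kulkarni-Nomizu product of $dz^2$ and $h$. This product depends only on the restriction of $h$ to $T\cC$. Hence $\cW$ is invariant under the orthogonal reflection in $T\cC$. The unit normal to $\cC$ is $\p_z-\p_t$, so the reflection interchanges $\p_z$ and $2L$ and fixes $Z$. This gives \eqref{BC}.

The right sides of \eqref{B} vanish at $z=0$. Eliminating $\p_z\psi_1$ and $\p_z\psi_2$, and using \eqref{BC}, gives \eqref{constr}.
\end{proof}

The \emph{boundary stress tensor} is the trace-free symmetric form $\Pi$ on $\cC$ with
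$$\Pi(\p_t,\p_t)=-4\psi_2,\qquad \Pi(\p_t,\eth)=-2\psi_1,\qquad \Pi(\eth,\eth)=-\psi_0 .$$
It is a fixed multiple of the electric part of $\cW$ with respect to the normal of $\cC$. Hence it depends only on $g$ and $g_\cC$, and it is multiplied by $b$ when $g_\cC$ is replaced by $b^{-2}g_\cC$. For $g_\Gamma$ one has $\Pi=g_\cC+3dt^2$. The equations \eqref{constr} are the momentum constraint $\dv\Pi=0$ along $\cC$.

Let $\mathbf e_0$ be the future unit normal to the plane spanned by $\Gamma$. By \eqref{constr}, the mean value of the covector $\Pi(\mathbf e_0,\cdot)$ over the torus $\cC\cap\{t^*=\mathrm{const}\}$ is independent of time. We compare it with the same quantity for the equilibrium tensors
$$b^{-3}(g_\cC+3\,\mathbf e^\flat\otimes\mathbf e^\flat),\qquad b>0,\quad \mathbf e=(1-|\mathbf v|^2)^{-1/2}(\mathbf e_0+\mathbf v),\quad \mathbf v\perp\mathbf e_0 .$$
These have energy density $b^{-3}(2+|\mathbf v|^2)/(1-|\mathbf v|^2)$, and the ratio of momentum to energy is $3\mathbf v/(2+|\mathbf v|^2)$. So the map from $(b,\mathbf v)$ to energy and momentum is a local diffeomorphism for $|\mathbf v|<1$.

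Given $g$ as in Theorem \ref{ThmI}, there is therefore a unique $(b,\mathbf e)=(1,\p_t)+O(\e)$ with the same energy and momentum as $g$. \emph{We take $A$ to be $b^{-1}$ times the boost carrying $\mathbf e$ to $\p_t$}. We apply Lemma \ref{nullgauge} and rename $A\Gamma$ as $\Gamma$. Then, for as long as the solution exists, the linear expression $\Pi[u]=\Pi-g_\cC-3dt^2$ in $u$ satisfies
\begin{equation}\label{charge}
\int_{\cC\cap\{t^*=\mathrm{const}\}}\Pi[u](\mathbf e_0,\cdot)\,dx=0 .
\end{equation}

\subsection{Function spaces.}
Let $\|\cdot\|_{S,I}$ be the norm of $H^S(M_I)$. The derivatives $\p_t,\p_1,\p_2$ are called tangential. Let $|\cdot|_{S,I}$ be the norm formed with tangential derivatives only, and let $|\cdot|^\ext_{S,I}$ be the same norm over $M_I\cap\{z\le1\}$. The interval is omitted when it is understood. We set
$$E_S(T)=\|u\|_{S,[T,T+1]} .$$
The Moser product and commutator inequalities and the interpolation inequalities hold on $M_I$ uniformly for $|I|\ge1$. This follows by summing over slabs of length between $1$ and $2$.

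\section{Linearized Equations}

From now on, $\psi_j$ and $y$ denote the components of a \emph{perturbation} $w$ of the constant solution. A prime on a function denotes $\p_z$.

\subsection{Bulk equations.}
Let $\cL=(\cB,\cR)$ be the linearization of \eqref{B}-\eqref{R} at $g_\Gamma$, and let $L_0=\p_t-\frac12f\p_z$. The components of $\cB w$ are
\begin{equation}\label{LB}
\p_z\psi_{j+1}-\bar\eth\psi_j-\tfrac32z^2y_j^+,\qquad L_0\psi_j+\tfrac32(2-j)z^2\psi_j-\eth\psi_{j+1}-\tfrac32z^2y_j^-,\qquad 0\le j\le3,
\end{equation}
where $(y_j^+)=(0,\rho,\bar\omega,-\lambda)$ and $(y_j^-)=(\sigma,\tau+\omega,U-\mu,-\nu)$.

The only quadratic terms in \eqref{R} which contribute to $\cR$ are $-z^3\bar\sigma\mu$, $-z^3\rho\mu$ and $-z^3\bar\tau\mu$. Thus $\cR w$ is the difference of the two sides of \eqref{R}, with $\frac12$ replaced by $\frac12f$ in the second line. The operator $\cL$ commutes with tangential derivatives.

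On smooth functions, $D_c$ has the inverse $D_c^{-1}\f=z^{-c}\int_0^z\zeta^{c-1}\f\,d\zeta$. For $c\ge1$, Hardy's inequality bounds its norm on $L^2(0,b)$ by $2$, for any $b$. The same bound holds with a weight $e^{-\eta z}$, $\eta\ge0$. Also $\p_zD_c=D_{c+1}\p_z$. Since $\cR$ is triangular, we may write
\begin{equation}\label{K}
y=\cK\psi+\cK_1(\cR w),
\end{equation}
where $\cK,\cK_1$ act along each generator from $z=0$ and are bounded on $H^i(0,b)$, $b\le2$, for every $i\ge0$.

\begin{lemma}\label{kernel}
For $0<\delta<1$, with norms taken on $(0,2)$ and $H^{-1}=(H^1_0)^*$,
$$\|z^2\cK\psi\|_{L^2}\le C\sum_{j=0}^3\big(\delta\|\psi_j\|_{L^2}+\delta^{-1}\|\psi_j\|_{H^{-1}}\big).$$
\end{lemma}

\begin{proof}
By \eqref{R}, $z^2\cK\psi(z)$ is a linear combination of integrals of $\psi_j,\bar\psi_j$, $j\le3$, over $0\le\zeta\le z$, against the kernels
$$\zeta,\qquad z,\qquad z-\zeta,\qquad z\zeta(z^2-\zeta^2),\qquad \zeta(z-\zeta)/z .$$
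These are bounded and Lipschitz in $\zeta$, uniformly in $z$. Fix $z$ and cut the kernel off within distance $\delta^2$ of the endpoints $0$ and $z$. The part removed has $L^2$ norm $O(\delta)$, and the remainder has $H_0^1$ norm $O(\delta^{-1})$.
\end{proof}

\subsection{Boundary equations.}
The conditions \eqref{BC} leave the values of $\psi_1$ and $\psi_2$ on $\cC$ undetermined. Much as in \cite{AA}, we close the system by using the constraints \eqref{constr} to evolve them. Define
$$\cP_0=\p_zf\p_z-2\p_t\p_z+3z,\qquad \cP=\cP_0+\Delta ,$$
so $\cP$ is the Regge-Wheeler operator. For $w$ satisfying \eqref{BC}, set
$$\Theta=\int_0^z(z-\zeta)\psi_0\,d\zeta,\qquad \Phi=z\psi_1|_{z=0}+\bar\eth\Theta,\qquad p=\psi_2|_{z=0}.$$
The function $p$ is real. We identify $\Phi=(\Phi_1+i\Phi_2)/\sqrt2$ with the real vector field $(\Phi_1,\Phi_2)$. Then $\eth p$ corresponds to $\nabla p$, and $2\Re\bar\eth\Phi=\dv\Phi$.

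A \emph{source term} is a real-linear expression in $\cL w$ formed by finitely many tangential derivatives, multiplications by $z$, operators $D_c^{-1}$ and restrictions to $z=0$.

\begin{lemma}\label{master}
The difference $\psi_1-\Phi'$ is a source term, and
\begin{equation}\label{Theta}
\cP_0\Theta=\psi_0|_{z=0}-2\eth\Phi+G,
\end{equation}
\begin{equation}\label{Phi}
\cP\Phi+2\nabla p=\bar\eth G+G_1,\qquad \Phi|_{z=0}=0,\qquad 2\p_tp-\dv\Phi'|_{z=0}=G_2,
\end{equation}
with source terms $G,G_1,G_2$. The terms $G_1,G_2$ are independent of $z$. If $w$ satisfies \eqref{charge}, they have mean zero on each torus $\cC\cap\{t^*=\mathrm{const}\}$.
\end{lemma}

\begin{proof}
The first claim follows by integrating the first expression in \eqref{LB} with $j=0$. Direct computation gives
$$(\cP_0\Theta)'=-2\big[L_0\psi_0+3z^2\psi_0+\tfrac32(z\Theta'-\Theta)\big].$$
By the equation for $\sigma$, the quantity $z\Theta'-\Theta=z^2D_2^{-1}\psi_0$ equals $-z^2\sigma$ up to a source term. By \eqref{LB}, the bracket then equals $\eth\Phi'$ up to a source term. Integration from $z=0$ gives \eqref{Theta}.

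Now apply $\bar\eth$, and use $\cP_0(z\f)=-2\p_t\f$ for $\f=\f(t,x)$. This gives \eqref{Phi}, with
$$G_1=(-2\p_t\psi_1+2\eth\psi_2+\bar\eth\psi_0)|_{z=0},\qquad G_2=2(\p_t\psi_2-\Re\bar\eth\psi_1)|_{z=0}.$$
As in Lemma \ref{bdry}, these are combinations of components of $\cB w$ at $z=0$. They are also constant multiples of the components of $\dv\Pi[w]$. The mean of $\dv\Pi[w]$ is a multiple of the time derivative of the integral in \eqref{charge}.
\end{proof}

\begin{remark}\label{sound}
If $\cL w=0$, then $R=(6\p_t+\Delta^2)\dv\Phi-2\Delta(3z-\Delta)p$ satisfies $\cP R=0$, and along $\cC$
$$R=2\Delta^2p,\qquad 6(2\p_t^2-\Delta)p=(\p_z-\p_t)R .$$
Thus $p$ satisfies a wave equation on $\cC$, with sound speed $1/\sqrt2$, forced by a normal derivative of the bulk field. This is the analog of the equation for the conformal factor in \cite{AA}. It appears below as the boundary condition \eqref{Robin}.
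\end{remark}

\section{Estimates for linearized solutions.}

The purpose of this section is to prove the following.

\begin{theorem}\label{linear}
There is an integer $m\ge2$, independent of $\Gamma$, such that the following holds. Let $w$ be smooth on $M_{(-\infty,T]}$ and vanish for $t^*$ sufficiently negative. Suppose $w$ satisfies \eqref{BC} and \eqref{charge}. Then
$$|\psi|_0^\ext\le C\|\cL w\|_{m-1},$$
with $C$ independent of $T$.
\end{theorem}

We decompose into modes $e^{s(t-v\cdot x)+iq\cdot x}$, where $q$ lies in the lattice dual to $\Gamma_0$ and $s=\eta+i\theta$ with $\eta\ge0$. Then $\p_t$ becomes $s$, $\nabla$ becomes $\kappa=iq-sv$, and $\Delta$ becomes $-K$, where
$$K=-\kappa\cdot\kappa=|k|^2-\eta^2|v|^2+2i\eta\,k\cdot v,\qquad k=q-\theta v .$$
Set $\Lambda=1+|s|+|q|$, which is comparable to $1+|s|+|k|$. Expanding $\Re(\bar sK)$ gives
\begin{equation}\label{dom}
\eta|s|^2+\Re(\bar sK)\ge(1-|v|)\,\eta\,(|s|^2+|k|^2).
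\end{equation}

In \S\S4.1-4.2 we study smooth scalar solutions on $[0,1]$ of
\begin{equation}\label{ODE}
\cP\Phi=(f\Phi')'-2s\Phi'+(3z-K)\Phi=F .
\end{equation}
We write $\|\Phi\|=\|e^{-\eta z}\Phi\|_{L^2(0,1)}$ and $\|\Phi\|_{(j)}=\sum_{i\le j}\|\Phi^{(i)}\|$.

The function $\f=e^{-sz}\Phi$ satisfies
$$(f\f')'-s(2z^3\f'+3z^2\f)-s^2(1+z^3)\f+(3z-K)\f=e^{-sz}F.$$
Multiplying by $-\bar s\bar\f$ and integrating over $[0,1]$ gives
\begin{multline}\label{id}
\eta\int\big[f|\f'|^2+(|s|^2(1+z^3)-3z)|\f|^2\big]+\Re(\bar sK)\int|\f|^2\\
+|s|^2|\f(1)|^2+\Re(\bar s\bar\f\f')(0)=-\Re\int\bar s\bar\f\,e^{-sz}F .
\end{multline}

Derivatives are estimated by
\begin{equation}\label{der}
\|\Phi\|_{(j+1)}+|\Phi^{(j+1)}(0)|\le C\big(\Lambda^2\|\Phi\|_{(j)}+\|F\|_{(j)}\big).
\end{equation}
To see this, differentiate \eqref{ODE} $j$ times, multiply by $-2e^{(1-2\eta)z}\bar\Phi^{(j+1)}$ and integrate the real part. The leading terms give $|\Phi^{(j+1)}(0)|^2$, plus the weighted integral of $|\Phi^{(j+1)}|^2$ with coefficient $f-(2j+1)f'+2\eta(2-f)\ge1$.

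We also use the coordinate $z_*=\int_0^zf^{-1}$, and a dot for $d/dz_*$. The function $R=e^{-sz_*}\Phi$ satisfies
\begin{equation}\label{Sch}
\ddot R-(s^2+V)R=fe^{-sz_*}F,\qquad V=f(K-3z).
\end{equation}

\subsection{High frequencies.}

\begin{lemma}\label{high}
Fix $c_0>0$. Suppose $\Phi$ solves \eqref{ODE} and satisfies one of the following conditions.

{\rm(a)} $\Phi(0)=0$. In this case set $F_0=0$.

{\rm(b)} $|K|\ge c_0|s|^2$ and
\begin{equation}\label{Robin}
\Phi'(0)=(s+b)\Phi(0)+F_0,\qquad b=3(2s^2+K)/K^2 .
\end{equation}
Then for $\Lambda$ sufficiently large,
$$\|\Phi\|+|\Phi(0)|\le C\Lambda^5(\|F\|+|F_0|).$$
\end{lemma}

\begin{proof}
If $|s|\ll|q|$ then $K$ is comparable to $|q|^2$. Hence in case (b) one has $|K|\ge c\Lambda^2$. Since $\Im s^2$ and $\Im K$ are $O(\eta\Lambda)$, it follows that
\begin{equation}\label{best}
|b|\le C\Lambda^{-2},\qquad|\Im b|\le C\eta\Lambda^{-3},\qquad|\Re(\bar sb)|\le C\eta\Lambda^{-2}.
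\end{equation}
Note also that $\f'(0)=\dot R(0)=b\Phi(0)+F_0$ in this case.

1. Suppose $\eta\ge\Lambda^{-4}$. By \eqref{dom}, \eqref{id}, \eqref{best} and the trace inequality at $z=0$,
$$\eta\big(\|\Phi\|^2+|\Phi(0)|^2\big)\le C\Lambda\big(\|\Phi\|\|F\|+|\Phi(0)||F_0|\big),$$
which gives the claim.

2. Suppose $\eta=0$. Then $K=|k|^2$ and $b$ are real, and \eqref{id} gives
\begin{equation}\label{flux}
\theta^2|\Phi(1)|^2\le|\theta|\big(\|\Phi\|\|F\|+|\Phi(0)||F_0|\big).
\end{equation}
Let $e=|\dot R|^2+(\theta^2-V)|R|^2$. Since $\dot R=e^{-sz_*}(f\Phi'-s\Phi)$, one has $e=2\theta^2|\Phi(1)|^2$ at $z=1$. For $Q=ze+f\Re(\bar R\dot R)-\frac12ff'|R|^2$, equation \eqref{Sch} gives
$$Q'=2|\dot R|^2-\big(zV'+\tfrac12(ff')'\big)|R|^2+O\big(|F|(|R|+|\dot R|)\big).$$
The coefficient of $|R|^2$ is $3Kz^3+O(1)$. At the endpoints, $Q(1)=2\theta^2|\Phi(1)|^2$ and $Q(0)=\Re(\bar R\dot R)(0)$. For any $\delta>0$,
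$$\|R\|^2+|R(0)|^2\le\delta\|\dot R\|^2+C_\delta\int_0^1z^3|R|^2dz .$$
Hence there is $k_0$ such that, for $|k|\ge k_0$, integration of $Q'$ and \eqref{flux} give
\begin{equation}\label{real}
\|\Phi\|+|\Phi(0)|\le C\Lambda(\|F\|+|F_0|).
\end{equation}
This argument uses only that $b$ is real with $|b|\le1$.

If $|k|\le k_0$ and $\Lambda$ is large, we are in case (a) and $|\theta|$ is large. Then $e$ is comparable to $|\dot R|^2+\theta^2|R|^2$, and $|e'|\le C(e+|F|^2)$. Gronwall's inequality from $z=1$ and \eqref{flux} again give \eqref{real}.

3. Suppose $0<\eta<\Lambda^{-4}$. Replace $s,K,b$ by $i\theta,|k|^2,\Re b$, and move the differences into $F$ and $F_0$. They are bounded by $C\eta(\|\Phi'\|+\Lambda\|\Phi\|+|\Phi(0)|)$. In case (b), $|k|$ is large. So \eqref{real} applies, and by \eqref{der} the new terms are absorbed, since $\eta\Lambda^3\le\Lambda^{-1}$.
\end{proof}

\subsection{All frequencies.}
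The exponents of \eqref{ODE} at the regular singular point $z=1$ are $0$ and $-2s/3$. For $\eta\ge0$ and smooth $F$, there is thus a unique smooth solution with prescribed $\Phi(1)$, and it is analytic if $F$ is. It solves the Volterra equation
$$f\Phi'(z)=-\int_z^1e^{-2s(z_*(\zeta)-z_*(z))}\big(F+(K-3\zeta)\Phi\big)\,d\zeta .$$
In particular, its $C^1$ norm is at most $C(|\Phi(1)|+\sup|F|)$, locally uniformly in $(s,K)$. It depends continuously on $(s,K)$, and holomorphically for $\eta>0$. Let $R_*$ be the solution with $F=0$ and $R_*(1)=1$. We record that
\begin{equation}\label{special}
\cP z=-2s-Kz,\qquad \cP(K+3z)=-(K^2+6s).
\end{equation}

\begin{lemma}\label{Dir}
For $(s,q)\ne(0,0)$, equation \eqref{ODE} has a unique smooth solution $\Phi=\cP^{-1}F$ with $\Phi(0)=0$. Outside any fixed neighborhood of $(0,0)$,
\begin{equation}\label{Dest}
\|\Phi\|_{(2)}+|\Phi'(0)|+|\Phi''(0)|\le C\Lambda^9\|F\|_{(1)} .
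\end{equation}
For $q=0$ and $s$ near $0$, the bound \eqref{Dest} holds for $s\Phi$, while $\|\Phi''\|+|\Phi''(0)|\le C\|F\|_{(1)}$.
\end{lemma}

\begin{proof}
We claim that $R_*(0)\ne0$. Suppose $F=0$ and $\Phi(0)=0$. Integration by parts gives
$$\int f|\f'|^2-3z|\f|^2=\int fz^2|(\f/z)'|^2\ge0 .$$
If $\eta>0$, then \eqref{dom} and \eqref{id} give $\Phi=0$. If $\eta=0$ and $s\ne0$, then \eqref{id} gives $\Phi(1)=0$, and so $\Phi=0$. If $s=0$, then $K=|q|^2>0$, and multiplying \eqref{ODE} by $\bar\Phi$ gives $\Phi=0$. This proves the claim.

Hence $\cP^{-1}F=\Phi_F-\Phi_F(0)R_*/R_*(0)$, where $\Phi_F$ is the solution vanishing at $z=1$. The estimate \eqref{Dest} follows from \eqref{der}, together with Lemma \ref{high} for large $\Lambda$ and compactness for bounded $\Lambda$.

For $q=0$ one has $K=-s^2|v|^2$. By \eqref{special} and \eqref{der}, $R_*=z+O(s)$ with all derivatives as $s\to0$. Multiplying $\cP R_*=0$ by $z$ and integrating gives
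$$R_*(0)=2s\int zR_*'+K\int zR_*=s+O(s^2).$$
The last two statements now follow from the formula for $\cP^{-1}$.
\end{proof}

The case $v=0$, $q=0$ of Lemma \ref{Dir} applies to $\cP_0$.

Set $Y=\cP^{-1}1$. For a single mode, the system \eqref{Phi} is equivalent to
\begin{equation}\label{solve}
\Phi=\cP^{-1}(\bar\eth G+G_1)-2\kappa pY,\qquad 2\cD\,p=G_2+\kappa\cdot\big(\cP^{-1}(\bar\eth G+G_1)\big)'(0),
\end{equation}
where
$$\cD=\cD(s,q)=s-KY'(0).$$

\begin{lemma}\label{det}
For all $\eta\ge0$ one has $|\cD|\ge c\Lambda^{-5}$ if $q\ne0$, and $|\cD|\ge c|s|\Lambda^{-6}$ if $q=0$.
\end{lemma}

\begin{proof}
Let $R_1=R_*/R_*(0)$. By \eqref{special}, $(K^2+6s)Y=KR_1-K-3z$. Therefore, for $K\ne0$,
\begin{equation}\label{Db}
(K^2+6s)\,\cD=K^2\big(s+b-R_1'(0)\big).
\end{equation}

1. \emph{Large $\Lambda$.} Suppose first that $|K|\le c_0|s|^2$, with $c_0$ small. Then $|s|$ is comparable to $\Lambda$. Near $z=1$, $z$ is a holomorphic function of $e^{-3z_*}$. Hence $z$ extends to a bounded holomorphic function of $z_*$ on a sector $|\arg z_*|\le\vartheta$, for some $0<\vartheta<\pi/4$. So does $Y$, since it is analytic at $z=1$ and solves a linear ODE.

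On one of the two boundary rays of the sector, $\Re(sz_*)\ge|s||z_*|\sin\vartheta$. On that ray, $R=e^{-sz_*}Y$ is a bounded solution of \eqref{Sch} with $F=1$ and $R(0)=0$. The explicit Dirichlet Green's function of $d^2/dz_*^2-s^2$ on the ray gives
$$|s|^2\sup|R|+|s||\dot R(0)|\le C\big((|K|+1)\sup|R|+1\big).$$
For $c_0$ small and $|s|$ large, this yields $|Y'(0)|=|\dot R(0)|\le C/|s|$, and so $|\cD|\ge|s|/2$. This fixes $c_0$.

If $|K|\ge c_0|s|^2$, apply Lemma \ref{high}(b) to $R_1$. By \eqref{Db}, $|F_0|\le2|\cD|$, and so $1\le C\Lambda^5|\cD|$.

2. \emph{There are no zeros with $(s,q)\neq(0,0)$ if $\eta=0$ or $v=0$.} In these cases $K$ is real and non-negative. If $K=0$, then $\cD=s\ne0$. If $K>0$ and $\cD=0$, then by \eqref{Db} the function $\f=e^{-sz}R_1$ satisfies
$$\f'(0)=\big(3K^{-1}+6s^2K^{-2}\big)\f(0).$$
With $\varpi=K+3z$, integration by parts gives
$$\int\big[f|\f'|^2+(K-3z)|\f|^2\big]+\frac3K|\f(0)|^2=\int\Big[f\varpi^2|(\f/\varpi)'|^2+\frac{K^2}\varpi|\f|^2\Big]>0 .$$
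The remaining boundary term in \eqref{id} is $6\eta|s|^2K^{-2}|\f(0)|^2\ge0$. The three cases in the proof of Lemma \ref{Dir} now give $R_1=0$, a contradiction.

3. \emph{The origin.} Let $q=0$. By \eqref{special} and Lemma \ref{Dir}, $2sY=-z-K\cP^{-1}z=-z+O(s)$. Hence $\cD/s=1+|v|^2sY'(0)$ extends continuously to $s=0$, with the value $1-\frac12|v|^2\ne0$.

4. \emph{General $v$.} Fix $q$, and deform $v$ to $0$ along a line segment. Consider the function $\cD$ if $q\ne0$, and $\cD/s$ if $q=0$. It is holomorphic in $s$ for $\eta>0$, and continuous in $(s,v)$ for $\eta\ge0$. By Steps 1-3, it has no zeros on the boundary of a large half-disc, uniformly during the deformation. It has no zeros inside when $v=0$. By the argument principle it has none for the given $v$.

The lower bounds for bounded $\Lambda$ follow by compactness.
\end{proof}

\subsection{Proof of Theorem \ref{linear}.}
Extend $w$ past $t^*=T$ by a linear extension operator in $t^*$ at fixed $(x,z)$, so that $w$ is smooth and compactly supported. This preserves \eqref{BC} and \eqref{charge}. Take the Fourier-Laplace transform of the real and imaginary parts of $w$. We reconstruct $\psi$ on $[0,1]$ from $\cL w$, for $\eta>0$.

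First, $p$ and $\Phi$ are given by \eqref{solve}. For $q=0$ we omit $G_1$ and $G_2$, which vanish by Lemma \ref{master}. In that case $\kappa$ and the symbol of $\bar\eth$ are $O(s)$. So by Lemmas \ref{Dir} and \ref{det}, the formulas \eqref{solve} remain bounded as $s\to0$. This also determines $\psi_1$, and its boundary value $\Phi'(0)$.

Next, by \eqref{Theta} and \eqref{special}, $\Theta+z\psi_0(0)/(2s)=\cP_0^{-1}(G-2\eth\Phi)$. Thus
$$\psi_0=\big(\cP_0^{-1}(G-2\eth\Phi)\big)''.$$
By Lemma \ref{Dir}, this controls $\psi_0$ and $\psi_0(0)$, again with no singularity at $s=0$.

Finally, \eqref{K} determines $\rho,\omega,\lambda$ from $\psi_0,\psi_1$ and $\cR w$. We then obtain $\psi_2,\psi_3,\psi_4$ in turn by integrating the first expression in \eqref{LB} from $z=0$. The initial values are given by $p$ and \eqref{BC}.

All integrations start at $z=0$, so they are bounded with the weight $e^{-\eta z}$. Multiplication by $e^{-sz}$ converts the transform in $t-v\cdot x$ into the transform in $t^*$. For the latter transform we have therefore shown that
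$$\hat\psi=\mathcal G(s,q)\,\widehat{\cL w},$$
where $\mathcal G:H^{m_1}(0,1)\to L^2(0,1)$ is holomorphic in $\Re s>0$, with norm at most $C\Lambda^{m_1}$. Here $m_1$ is a universal integer.

The multiplier $(1+s+|q|)^{-m_1}\mathcal G$ is bounded and holomorphic. By the Paley-Wiener theorem it defines a bounded operator on $L^2$ in $(t^*,x)$. This operator is causal: its output for $t^*\le T$ depends only on its input for $t^*\le T$. The input here is $(1+\p_t+|q|)^{m_1}\cL w$, an expression which is local in $t^*$. The theorem follows, with $m=2m_1+1$. \qed

\section{Energy estimates}

In this section, $u$ comes from a smooth solution of \eqref{Ein} in null gauge on $M_{[T_0,T]}$, $T\ge T_0+1$, and satisfies \eqref{charge}. Norms are over $[T_0,T]$ unless indicated. Set
$$a=\|u\|_{C^1(M_{[T_0,T]})},\qquad \cE_S=E_S(T_0)+a\|u\|_S .$$
We assume $a$ is so small that $dt^*$ is uniformly timelike for $\bar g$ and $\{z=2\}$ is spacelike.

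Let $w=(\psi,y)=\chi(t^*-T_0)u$, where $\chi=0$ near $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Then $w$ satisfies \eqref{BC} and \eqref{charge}. The nonlinear terms in \eqref{B} contain at most one derivative, and those in \eqref{R} contain none. Hence
\begin{equation}\label{Lw}
\|\cB w\|_{S-1}+\|\cR w\|_S\le C\cE_S .
\end{equation}

Let $\p^I$ be a derivative of order $|I|\le S$ containing $i$ factors $\p_z$, and let $\f_j=\p^I\psi_j$. Since $[\p_z,L_0]=\frac32z^2\p_z$, equation \eqref{B} and the commutator inequality give
\begin{equation}\label{comm}
\p_z\f_{j+1}-\bar Z\f_j=F_j^+,\qquad L\f_j+\tfrac32(2-j+i)z^2\f_j-Z\f_{j+1}=F_j^- .
\end{equation}
Here $L,Z$ are the frame fields of the solution itself. Each $F_j^\pm$ is a sum of three parts. The first is $\frac32\p^I(z^2y_j^\pm)$. The second is linear in the derivatives of $\psi$ of order less than $|I|$, and is absent if $i=0$. The third has $L^2$ norm at most $C\cE_S$.

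For $0\le j\le3$, consider the vector field
$$\cJ_j=|\f_j|^2L+|\f_{j+1}|^2\p_z-2\Re(\bar\f_j\f_{j+1}Z).$$
It is null and future directed, so its flux through any future spacelike boundary is non-negative. With the divergence taken with respect to $dt\,dx\,dz$, we have
\begin{equation}\label{J}
\begin{gathered}
dt^*(\cJ_j)\ge c(|\f_j|^2+|\f_{j+1}|^2),\qquad dz(\cJ_j)=|\f_{j+1}|^2-\tfrac12f|\f_j|^2+O(az^3|\f|^2),\\
\dv\cJ_j=-\tfrac32(3-2j+2i)z^2|\f_j|^2+O(|\f||F|+a|\f|^2).
\end{gathered}
\end{equation}
For a positive function $H(z)$, the Bel-Robinson current is
$$\cJ^H=\sum_{j=0}^3w_j\cJ_j,\qquad w_j=\binom3jH^{3-j}.$$
If $H(0)=\frac12$ and $i=0$, then by \eqref{BC}
\begin{equation}\label{noflux}
dz(\cJ^H)=|\f_4|^2+|\f_3|^2-\tfrac14|\f_1|^2-\tfrac1{16}|\f_0|^2=0\quad\text{at } z=0 .
\end{equation}

\subsection{Short-time and red-shift estimates.}

\begin{lemma}\label{short}
There is $c>0$, independent of $S$, such that if $a\le c$ and $T\le T_0+3$, then $\|u\|_S\le C_SE_S(T_0)$ for all $S$.
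\end{lemma}

\begin{proof}
Let $N_S(t)=\|u\|_{S,[T_0,t]}$ and $N_{-1}=0$. Let $e(t)$ be the sum of the squared $L^2$ norms, on the slice $\{t^*=t\}$, of the tangential derivatives of $\psi$ of order $\le S$, and of all its derivatives of order $\le S$ in $z\ge\frac12$. Apply the divergence theorem to $\cJ^H$ with $H=\frac12$. When $i>0$, first multiply by a cutoff function vanishing near $z=0$. By \eqref{J} and \eqref{noflux},
$$e(t)\le C\big(E_S(T_0)^2+N_S(t)^2\big).$$

For $z\le\frac12$ and $a$ small, the equations \eqref{B} can be solved for all five derivatives $\p_z\psi_j$. By induction on $i$, every derivative of $\psi$ of order $\le S$ is then bounded in $L^2$ by tangential ones, up to $C(E_S(T_0)+N_{S-1})$.

Next apply $\p^I$ to \eqref{R} and use Hardy's inequality. The top order quadratic terms are $O(a|\p^Iy|)$, with a constant independent of $S$, and so are absorbed. The remaining quadratic terms and the cutoff terms are bounded by $C(E_S(T_0)+N_{S-1})$. Altogether
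$$N_S(t)^2\le C\Big(E_S(T_0)^2+N_{S-1}(t)^2+\int_{T_0}^te\Big).$$
The result follows from Gronwall's inequality and induction on $S$.
\end{proof}

Below, $c_S$ denotes a small positive constant, which we take to be non-increasing in $S$.

\begin{lemma}\label{red}
If $S\ge1$ and $a\le c_S$, then $\|u\|_S\le C(|\psi|_S^\ext+E_S(T_0))$.
\end{lemma}

\begin{proof}
Fix $z_0<1$. In $\{z\le z_0\}$, the expressions \eqref{LB} give each $\p_z\psi_j$ in terms of $w$, tangential derivatives of $\psi$, and $\cB w$. By \eqref{K}, \eqref{Lw} and induction on the number of $z$-derivatives,
\begin{equation}\label{ell}
\|w\|_{H^S(z\le z_0)}\le C(z_0)\big(|\psi|_S^\ext+\cE_S\big).
\end{equation}

For $B$ large, consider in the region $z\ge1-\frac1{2B}$ the current
$$\cJ=e^{-Bz}\Big(\sum_j\cJ_j+|\p^Iy|^2\p_z\Big).$$
In this region $\frac12Bf\le\frac34$. By \eqref{J}, the coefficient of $|\f_0|^2$ in $e^{Bz}\dv\cJ$ is at most $-\frac92z^2+\frac34\le-2$. By \eqref{J} and the radial equations, the coefficients of $|\f_j|^2$, $j\ge1$, and of $|\p^Iy|^2$ are at most $C-B$. The remaining linear terms of top order contribute $O(|\p^Iy||\f|)$. Choosing first $B$ large and then $c_S$ small, we obtain
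$$e^{Bz}\dv\cJ\le-|\p^Iw|^2+C\sum_{|I'|<|I|}|\p^{I'}w|^2+\mathcal F,\qquad \|\mathcal F\|_{L^1}\le C\cE_S^2 .$$

Multiply $\cJ$ by a cutoff function which vanishes for $z\le1-\frac1{2B}$ and equals $1$ for $z\ge z_0=1-\frac1{4B}$, and integrate. The fluxes through $z=2$ and $t^*=T$ are non-negative, and the cutoff term is bounded by \eqref{ell}. Induction on $|I|$ gives $\|w\|_S\le C(|\psi|_S^\ext+\cE_S)$. Since $\|u\|_S\le\|w\|_S+CE_S(T_0)$, the term $a\|u\|_S$ can be absorbed.
\end{proof}

\begin{proposition}\label{iled}
If $S\ge m+1$ and $a\le c_S$, then $\|u\|_{S-m}\le C\cE_S$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{linear} to the tangential derivatives of $w$ of order $\le S-m$. These also satisfy \eqref{BC} and \eqref{charge}. By \eqref{Lw}, $|\psi|^\ext_{S-m}\le C\|\cL w\|_{S-1}\le C\cE_S$. Now use Lemma \ref{red}.
\end{proof}

\subsection{The top order estimate.}
Assume now that $T-T_0\ge2$. Set $\eta=1/(T-T_0)$ and $J=[T_0,T-1]$.

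\begin{lemma}\label{BR}
If $a\le c\eta$, with $c$ small, then
$$\eta^4\big(|\psi|^\ext_{S,J}\big)^2\le C\|u\|_S\big(|z^2y|_{S,J}+\cE_S\big).$$
\end{lemma}

\begin{proof}
Take $i=0$ and $H=\frac12f+\eta z$. We work in $M_J\cap\{z\le z_\eta\}$, where $f(z_\eta)=-\eta$. In this region $H\ge\frac12\max(\eta,|f|)$. Since $\bar g^{-1}(dz,dz)=f+O(a)$, the hypersurface $z=z_\eta$ is spacelike.

By \eqref{J} and the identities $w_j'=(3-j)w_jH'/H$ and $w_{j-1}'=jw_jH'$, the coefficient of $|\f_j|^2$ in $\dv\cJ^H$ is, for $j\le3$,
$$w_j\Big[(3-2j)\frac{f'}2+\Big(j-(3-j)\frac f{2H}\Big)H'\Big]=w_j\Big[(3-j)\frac{f'}2\Big(1-\frac f{2H}\Big)+O(\eta)\Big]\le C\eta w_j .$$
The coefficient of $|\f_4|^2$ is zero. Hence, for a fixed large $B$,
$$\dv\big(e^{-B\eta(t^*-T_0)}\cJ^H\big)\le-c\eta\sum_jw_j(|\f_j|^2+|\f_{j+1}|^2)+C(|\f||F|+a|\f|^2).$$
Here we used that the exponential factor lies between $e^{-B}$ and $1$.

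Integrate this inequality. The flux at $z=0$ vanishes by \eqref{noflux}, and the two future fluxes are non-negative. Since $w_j\ge(\eta/2)^3$, the result follows from the description of $F$ after \eqref{comm}.
\end{proof}

By \eqref{K}, the term $|z^2y|_S$ is apparently of the same order as $\|u\|_S$. Estimated that way, it would allow exponential growth. The next lemma shows that it is effectively of lower order. The reason is that $\psi_4$ is absent from the radial equations.

\begin{lemma}\label{gain}
For $S\ge1$ and $0<\delta\le\frac12$,
$$|z^2y|_{S,J}\le C\big(\delta\|u\|_S+\delta^{-3}(\|u\|_{S-1}+\cE_S)\big).$$
\end{lemma}

\begin{proof}
Let $\tilde w=(\tilde\psi,\tilde y)=\chi(T-t^*)w$, which has compact support in time. Since $t^*$ increases along the generators, $\cK\psi=\cK\tilde\psi$ on $M_J$. By \eqref{K} and \eqref{Lw}, it suffices to estimate $|z^2\cK\tilde\psi|_{S}$. Note that
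$$\|\cB\tilde w\|_{S-1}\le C(\|u\|_{S-1}+\cE_S).$$

Take the Fourier transform on $\cC$ at fixed $z$. The derivatives $(\p_t,\nabla)$ become $(i\theta,ik)$, with $\theta,k$ real. In this proof let $\Lambda=1+|\theta|+|k|$, and take norms over $0<z<2$. For each $j\le3$, the two expressions in \eqref{LB} give
$$|k|\,\|\tilde\psi_j\|_{H^{-1}}\le C\big(\|\tilde w\|_{L^2}+\|\cB\tilde w\|_{L^2}\big),\qquad |\theta|\,\|\tilde\psi_j\|_{H^{-1}}\le C\big((1+|k|)\|\tilde w\|_{L^2}+\|\cB\tilde w\|_{L^2}\big).$$
Use the first when $|k|\ge\delta^2\Lambda$, and the second otherwise. In both cases
$$\Lambda\|\tilde\psi_j\|_{H^{-1}}\le C\delta^2\Lambda\|\tilde w\|_{L^2}+C\delta^{-2}\big(\|\tilde w\|_{L^2}+\|\cB\tilde w\|_{L^2}\big).$$
Multiply by $\Lambda^{S-1}$, and apply Plancherel's theorem and Lemma \ref{kernel}.
\end{proof}

\begin{proposition}\label{top}
Let $n=16m$, $S\ge m+1$ and $\ell=T-T_0\ge1$. If $a\le c_S\ell^{-n}$, then
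\begin{equation}\label{two}
\|u\|_S\le C_S\,\ell^nE_S(T_0),\qquad \|u\|_{S-m}\le C_SE_S(T_0).
\end{equation}
\end{proposition}

\begin{proof}
For $\ell\le2$ this is Lemma \ref{short}. Otherwise, Lemma \ref{short} on $[T-2,T]$ and Lemma \ref{red} on $J$ give
$$\|u\|_S\le C\|u\|_{S,J}\le C\big(|\psi|^\ext_{S,J}+E_S(T_0)\big).$$
By Lemmas \ref{BR} and \ref{gain}, it follows that
$$\|u\|_S\le C\ell^4\big(\delta\|u\|_S+\delta^{-3}(\|u\|_{S-1}+\cE_S)\big).$$
By interpolation and Proposition \ref{iled},
$$\|u\|_{S-1}\le\delta^4\|u\|_S+C\delta^{4-4m}\|u\|_{S-m}\le\delta^4\|u\|_S+C\delta^{4-4m}\cE_S .$$
Thus $\|u\|_S\le C\ell^4(\delta\|u\|_S+\delta^{1-4m}\cE_S)$. Taking $\delta$ to be a small multiple of $\ell^{-4}$ gives
$$\|u\|_S\le C\ell^{16m}\big(E_S(T_0)+a\|u\|_S\big).$$
For $c_S$ small the last term is absorbed, which proves the first estimate. It also shows that $\cE_S\le CE_S(T_0)$. The second estimate then follows from Proposition \ref{iled}.
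\end{proof}

The essential feature of \eqref{two} is that $m$ and $n$ do not depend on $S$.

\section{Completion of Proofs.}

\begin{proof}[Proof of Theorem \ref{ThmI}]
Let
$$N_1=4n+2,\qquad S_1=(2N_1+1)m+4 .$$
Choose $S_0$ from Lemma \ref{nullgauge} with $S=S_1+2$, and choose $A$ as in \S2.3. We may assume $\e>0$. This gives a solution in null gauge on $M_{[0,1]}$ which satisfies (i), \eqref{charge} and $E_{S_1}(0)\le C\e$.

Consider those $T\ge1$ for which the solution extends smoothly in null gauge to $M_{[0,T]}$, with
\begin{equation}\label{boot}
\|u\|_{C^1(M_{[t,t+1]})}\le\e^{1/2}(1+t)^{-2n-1},\qquad 0\le t\le T-1 .
\end{equation}
For $\e$ small, $T=1$ has this property.

Let $t'\le t\le T-1$ with $1+t\le2(1+t')^2$. By \eqref{boot}, Proposition \ref{top} applies on $[t',t+1]$ and its subintervals, at all orders from $m+1$ to $S$, provided that
\begin{equation}\label{good}
\e^{1/2}(1+t')^{-1}\le2^{-n}c_S .
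\end{equation}
We take $\e_0$ so small that \eqref{good} holds for $S=S_1$ and all $t'\ge0$. In Steps 1-3, $S=S_1$.

\medskip

1. \emph{Polynomial growth of high norms.} With $1+t'=(1+t)^{1/2}$, the first estimate in \eqref{two} gives $E_S(t)\le C(1+t)^nE_S(t')$. Iterate this until $t'\le1$, and then use Lemma \ref{short}. The number of steps is $O(1+\log\log(3+t))$, and the exponents sum to at most $2n$. Hence
\begin{equation}\label{grow}
E_S(t)\le C\e(1+t)^{2n+1}.
\end{equation}

2. \emph{Decay of low norms.} We claim that, whenever $S\ge(2N+1)m+1$,
\begin{equation}\label{pig}
E_{S-(2N+1)m}(t)\le C(1+t)^{-N}E_S(t/2).
\end{equation}
For $t\le4N$ this is contained in \eqref{two}. Otherwise, divide $[t/2,t]$ into $2N$ equal intervals. By the second estimate in \eqref{two}, the first interval contains a unit interval $[t_1,t_1+1]$ with
$$E_{S-m}(t_1)\le Ct^{-1/2}E_S(t/2).$$
Restart at $t_1$, with $S-m$ in place of $S$, and choose $t_2$ in the second interval in the same way. After $2N$ steps, one more application of \eqref{two} on $[t_{2N},t+1]$ gives \eqref{pig}.

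Taking $N=N_1$, and using \eqref{grow} and the embedding $H^4\subset C^1$, we obtain
\begin{equation}\label{improve}
\|u\|_{C^1(M_{[t,t+1]})}\le CE_4(t)\le C\e(1+t)^{-2n-1}.
\end{equation}

3. \emph{Global existence.} For $\e_0$ small, \eqref{improve} is a strict improvement of \eqref{boot}. By \eqref{cont}, the set of $T$ considered above is open in $[1,\infty)$.

The set is also closed. Indeed, the smallness condition in Lemma \ref{short} is independent of $S$. So all Sobolev norms of $u$ remain bounded as $T$ increases to a finite limit, and $u$ and $h$ extend smoothly to the limiting slice.

Hence the solution exists on $M_{[0,\infty)}$. Since $h$ is a smooth function of $(z,u)$, equal to $dt^2$ at $u=0$, the estimate \eqref{improve} gives (ii).

4. \emph{Rapid decay.} Now let $S\ge S_1$ be arbitrary. Condition \eqref{good} holds for all $t'\ge t_S$, for some finite $t_S$. Stop the iteration in Step 1 when $t'$ first falls below $(1+t_S)^2$. Since $u$ is smooth, this gives
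$$E_S(t)\le C_S(1+t)^{2n+1},$$
with $C_S$ depending on the solution. The estimate \eqref{pig} holds for $t\ge2t_S$. As $S$ and $N$ are arbitrary and $n$ is fixed, every Sobolev norm of $u$ decays faster than any power of $t$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorII}]
The solution induces $[g_\cC]$ on all of $\cC\cap\{t^*\ge0\}$. Since $\Pi[u]$ is linear in $u|_{z=0}$, the statement on the stress tensor follows from Step 4 above.

Let $a_T$ be the supremum of $|u|$ over $\{t^*\ge T\}$, so that $a_T\le C\e$ and $a_T\to0$. In this region $\bar g^{-1}(dz,dz)=f+O(a_T)$ and $L(z)=-\frac12f+O(a_T)$. Where $z>1+Ca_T$, the function $z$ increases along future causal curves, so these curves cannot reach $\cC$. Where $z<1-Ca_T$, the null integral curves of $L$ reach $\cC$ in finite time. Hence the event horizon lies in $|z-1|\le Ca_T$ for $t^*\ge T$.
\end{proof}

\end{document}
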